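\documentclass[a4paper,12pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bN}{{\mathbb N}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diam}{\operatorname{diam}}

\title{Bounded length functions on finitely generated groups, and uniformly
Lipschitz actions on $L^1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that each countable group is contained in an infinite, finitely
generated simple group $\Gamma$ such that all uniformly Lipschitz actions of
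$\Gamma$ on $L^1$-spaces have bounded orbits. This solves a problem posed by
C.~Dru\c{t}u and J.~Mackay \cite{DM}. The actions need not be affine, and
$L^1$ can be replaced by any metric space that embeds coarsely into a Banach
lattice of finite cotype or into the predual of a von Neumann algebra.
\end{abstract}

\section{Introduction}

An action of a group $\Gamma$ on a metric space is called {\em uniformly
Lipschitz} if all elements of $\Gamma$ act with a common Lipschitz constant.
As in \cite{DM}, where the notation of \cite{BFGM} is adapted, $\Gamma$ is said
to have {\em property $(\bar F_B)$} if all its uniformly Lipschitz affine
actions on the Banach space $B$ have bounded orbits.

No infinite countable group has this property for every $B$. Extending work of
Brown and Guentner \cite{BG}, Haagerup and Przybyszewska \cite{HP} constructed
for each second countable locally compact group $G$ a proper affine isometric
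action on the $\ell^2$-sum of the spaces $L^{2n}(G)$, $n\in\bN$. On the other
hand, higher rank lattices have $(\bar F_B)$ for all uniformly convex $B$, and
thus for $L^p$ with $1<p<\infty$ \cite{La,Op,LS}.

The case $p=1$ is different. Property (T) forces isometric actions on $L^1$ to
have bounded orbits, and even fixed points \cite{BFGM,BGM}. But Dru\c{t}u and
Mackay \cite{DM} proved that $(\bar F_{\ell^1})$ fails for all acylindrically
hyperbolic groups. Gartland, Vergara and Zheng \cite{GVZ} proved that it fails
for all infinite finitely generated groups with property A, which include the
higher rank lattices. The problem of finding an infinite finitely generated
group with $(\bar F_{\ell^1})$, or even with $(\bar F_{L^1})$, is posed in the
introduction of \cite{DM}.

Our main result, Theorem \ref{thm:main}, is that such groups exist. Every
countable group lies in an infinite simple group $\Gamma$ with a finite
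generating set $T$ and a constant $C$ such that
$$
\sup_{g\in\Gamma}\|g\xi-\xi\|\le C L^2\max_{t\in T}\|t\xi-\xi\|,\qquad \xi\in Y,
$$
whenever $\Gamma$ acts by $L$-Lipschitz maps on a subset $Y$ of an
$L^1$-space. The same group has bounded orbits under all uniformly Lipschitz
actions, affine or not, on Hilbert spaces, on $L^p$-spaces with $p<\infty$, on
the trace class, and on metric spaces of finite asymptotic dimension.

The proof builds on two devices from \cite{HP}. The first is to take one map
for each scale, with summable Lipschitz constants, and to form the direct sum
\cite[Theorem 6.5]{HP}. We use it in the contrapositive. If a group $H$ has no
coarse embedding into $L^1$, then this construction must fail at some scale.
This produces finite annuli $A_1,A_2,\ldots$ in $H$, independent of the action,
each containing an element of bounded displacement.

The second device is to measure an alternating product by adding the lengths
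of its factors, and to make the $n$-th item of a countable list more expensive
as $n$ grows \cite[Theorem 4.5]{HP}. With such a length we build a finitely
generated ring $R\supset H$ with elements $x,y$, in which every $r\in R$
satisfies $r=xay$ for all $a$ in some annulus $A_n$. The definition of $x$
refers to $x$ itself, and the length makes the recursion terminate. The group
$\Gamma$ is a quotient of the elementary matrix group $E_3(R)$.

The method also gives an alternative for any class of spaces closed under
rescaling, ultralimits and $\ell^p$-sums. Either all countable groups act
properly on spaces in the class, or some infinite finitely generated group has
only bounded orbits on them (Corollary \ref{cor:alt}).

Fixed points cannot be expected in place of bounded orbits, since every
infinite countable group has a uniformly Lipschitz affine action on $\ell^1$
without a fixed point \cite[Section 1.1]{DM}. We do not claim that our groups
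are finitely presented.

\section{Length functions and coarsely invariant maps}

We begin with the terminology used throughout.

\begin{df}
A {\em length function} on a group $G$ is a map $\ell:G\to[0,\infty)$ with
$$
\ell(e)=0,\qquad \ell(g^{-1})=\ell(g),\qquad \ell(gh)\le \ell(g)+\ell(h).
$$
It may vanish at elements other than $e$.

A map $\phi$ between metric spaces is a {\em coarse embedding} if there are
non-decreasing functions $\rho_\pm:[0,\infty)\to[0,\infty)$, with
$\rho_-(t)\to\infty$ as $t\to\infty$, such that
$$
\rho_-(d(\xi,\eta))\le d(\phi(\xi),\phi(\eta))\le\rho_+(d(\xi,\eta)).
$$
\end{df}

Countable groups carry a left invariant metric with finite balls, which is
unique up to coarse equivalence \cite[Theorems 2.8 and 4.5]{HP}. In particular,
the inclusion of a subgroup is a coarse embedding. An isometric action of a
countable group is called {\em proper} if its orbit maps are coarse embeddings.
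On a finitely generated group we use the word metric $|g^{-1}h|$ of a finite
symmetric generating set.

\begin{df}
A map $F$ from a group $G$ to a metric space is {\em coarsely invariant}, with
{\em control} $\rho$, if $\rho:[0,\infty)\to[0,\infty)$ is non-decreasing and
$$
d(F(\gamma g),F(\gamma h))\le\rho\big(d(F(g),F(h))\big),
\qquad \gamma,g,h\in G.
$$
\end{df}

\begin{ex}\label{ex:orbit}
If $G$ acts by $L$-Lipschitz maps, then each orbit map $g\mapsto g\xi$ is
coarsely invariant with $\rho(t)=Lt$. If $\pi$ is a representation on a Banach
space with $\sup_g\|\pi(g)\|\le L$, and $b$ is a quasi-cocycle, so that
$\|b(gh)-b(g)-\pi(g)b(h)\|\le c$, then $b$ is coarsely invariant with
$\rho(t)=Lt+2c$.
\end{ex}

\begin{lem}\label{lem:length}
Let $F:G\to Y$ be coarsely invariant with control $\rho$.
\begin{enumerate}
\item The formula $\ell_F(g)=\sup_{\gamma\in G}d(F(\gamma),F(\gamma g))$
defines a length function, and
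\begin{equation}\label{eq:lF}
d(F(g),F(h))\le \ell_F(g^{-1}h)\le\rho\big(d(F(g),F(h))\big).
\end{equation}
\item If $\phi:Y\to Z$ is a coarse embedding, then $\phi\circ F$ is coarsely
invariant, and it is bounded only if $F$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\ell_F(g^{-1}h)=\sup_\gamma d(F(\gamma g),F(\gamma h))$. This gives
\eqref{eq:lF} and shows that $\ell_F(g^{-1}h)$ is a finite left invariant
pseudometric, which proves 1.

For 2, let $\tau(t)=\sup(\{0\}\cup\{s:\rho_-(s)\le t\})<\infty$. Then
$d(\xi,\eta)\le\tau(d(\phi(\xi),\phi(\eta)))$. Both assertions follow, with
control $\rho_+\circ\rho\circ\tau$.
\end{proof}

We shall use two known results.

\begin{thm}[Hall \cite{Ha}]\label{thm:hall}
Every countable group is a subgroup of a finitely generated simple group.
\end{thm}

\begin{thm}[\cite{Gr,Os,Oz}]\label{thm:monster}
There is a finitely generated group with no coarse embedding into any Banach
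lattice of finite cotype, nor into the predual of any von Neumann algebra.
\end{thm}

The second statement combines the following facts. Refining Gromov's
construction \cite{Gr}, Osajda \cite{Os} found a finitely generated group whose
Cayley graph contains a sequence of expanders isometrically. By
\cite[Theorem A.1]{Oz}, such a graph does not embed coarsely into a Banach
space whose unit ball is uniformly homeomorphic to a subset of a Hilbert space.
This covers Banach lattices of finite cotype, where one may pass to a separable
sublattice (see \cite{Oz} and \cite[Section 1.1]{MN}). It also covers preduals
of von Neumann algebras \cite{Ra}.

\section{Annuli in groups without a coarse embedding}

In this section we show that the absence of a coarse embedding can be detected
on finite sets that do not depend on the map.

\begin{df}
A class $\cY$ of metric spaces, taken up to isometry, is {\em stable} if it is
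closed under the following operations:
\begin{itemize}
\item multiplying the metric by a positive constant;
\item taking ultralimits of sequences of pointed spaces;
\item for one fixed $p\in[1,\infty)$, passing from pointed spaces $(Y_k,o_k)$,
$k\in\bN$, to their $\ell^p$-sum
$\{(\xi_k):\sum_k d(\xi_k,o_k)^p<\infty\}$, with the metric
$(\sum_k d(\xi_k,\eta_k)^p)^{1/p}$.
\end{itemize}
\end{df}

\begin{ex}\label{ex:stable}
For integers $q,c\ge2$, consider the real Banach lattices in which all finite
families satisfy
$$
\sum_i\|\xi_i\|^q\le c\,{\mathbb E}\Big\|\sum_i\varepsilon_i\xi_i\Big\|^q,
$$
where the $\varepsilon_i$ are independent uniform signs. The inequality passes
to ultraproducts and to $\ell^q$-sums, so this class is stable. Each Banach
lattice of finite cotype belongs to one of these countably many classes. By
Khintchine's inequality, all $L^1$-spaces belong to a single one, with $q=2$.

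The preduals of von Neumann algebras form a stable class with $p=1$. Closure
under ultraproducts is a theorem of Groh, see \cite{Ra}.
\end{ex}

\begin{lem}\label{lem:annuli}
Let $H$ be a finitely generated group and $\cY$ a stable class. Let $\cF$ be
either the family of all maps from $H$ to members of $\cY$, or the family of
all orbit maps of isometric actions of $H$ on members of $\cY$. Assume that
$\cF$ contains no coarse embedding.

Then there is $K>0$ such that for every $m\in\bN$ there is an integer $m'>m$
with the following property. For every $1$-Lipschitz $F\in\cF$ one can find
$g,h\in H$ with
$$
m<|g^{-1}h|\le m'\qquad\mbox{and}\qquad d(F(g),F(h))\le K.
$$
\end{lem}

\begin{proof}
Suppose not, and let $k\in\bN$. Since $K=k^3$ fails, there is $m_k$ such that
for each $m'>m_k$ some $1$-Lipschitz $F_{k,m'}\in\cF$ satisfies
$$
d(F_{k,m'}(g),F_{k,m'}(h))>k^3\qquad\mbox{whenever } m_k<|g^{-1}h|\le m'.
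$$
Take an ultralimit as $m'\to\infty$, with base points $F_{k,m'}(e)$. We obtain
a $1$-Lipschitz map $F_k:H\to Y_k\in\cY$ with $d(F_k(g),F_k(h))\ge k^3$
whenever $|g^{-1}h|>m_k$.

Multiply the metric of $Y_k$ by $k^{-2}$, and let $Y\in\cY$ be the $\ell^p$-sum
of these spaces, based at the points $F_k(e)$. Since $\sum k^{-2}<2$, the map
$F=(F_k)_k$ takes values in $Y$ and is $2$-Lipschitz. Moreover
$d(F(g),F(h))\ge k$ when $|g^{-1}h|>m_k$. Hence $F$ is a coarse embedding.

In the case of orbit maps, an element $g$ moves the base points by at most
$|g|$ in the ultralimit, and by at most $k^{-2}|g|$ in the $k$-th summand. So
the isometric actions pass to $Y_k$ and to $Y$, and $F$ is an orbit map. In
both cases $F\in\cF$, a contradiction.
\end{proof}

\begin{rem}
The summation is that of \cite{BG,HP}. Ostrovskii \cite{Ost} and Tessera
\cite{Te} used related compactness arguments to characterize non-embeddability
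by Poincar\'e inequalities.
\end{rem}

\section{Construction of a ring $R$ from $H$}

Let $H$ be an infinite group with a finite symmetric generating set $S$, and
let $A_1,A_2,\ldots$ be pairwise disjoint non-empty finite subsets of $H$.
Since balls are finite,
\begin{equation}\label{eq:escape}
\min_{a\in A_n}|a|\to\infty\qquad\mbox{as }n\to\infty.
\end{equation}

\begin{df}
Let $\Omega$ be the set of sequences $\omega=(h_1,h_2,\ldots)$ in $H$ with
$h_i=e$ for all but finitely many $i$. The {\em length} of such a sequence, or
of a finite sequence, is
$$
\|\omega\|=\sum_i|h_i|.
$$
We write $(a,\omega)$ for the sequence $(a,h_1,h_2,\ldots)$. Let $M$ be the
vector space over the field $\bF_2$ with basis $\Omega$, and let $M_m$ be the
span of the sequences of length at most $m$. Define linear operators $h$ (for
$h\in H$), $y$ and $z$ on $M$ by
$$
h(a,\omega)=(ha,\omega),\qquad y\omega=(e,\omega),\qquad
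z(a,\omega)=\begin{cases}\omega&\mbox{if }a=e,\\0&\mbox{if }a\ne e.\end{cases}
$$
\end{df}

The action of $H$ is faithful. Each operator in $S\cup\{y,z\}$ maps $M_m$ into
$M_{m+1}$, and
\begin{equation}\label{eq:orth}
zy=1,\qquad zay=0\quad\mbox{for }a\in H\setminus\{e\}.
\end{equation}

Let $\cP$ be the free unital $\bF_2$-algebra with one variable for each member
of $S\cup\{y,z\}$ and one further variable $X$. For $f\in\cP$ and an operator
$x$ on $M$, let $f(x)$ be the operator obtained by substituting $x$ for $X$ and
the operators above for the other variables.

The set $\cP\times\bN$ is countable. By \eqref{eq:escape} we can choose
distinct indices $n(f,k)$, for $(f,k)\in\cP\times\bN$, such that $|a|>\deg f$
for all $a\in A_{n(f,k)}$. Put $f_a=f$ for $a\in A_{n(f,k)}$, and $f_a=0$ for
the remaining $a\in H$. Then
\begin{equation}\label{eq:deg}
f_a=0\quad\mbox{or}\quad\deg f_a<|a|,\qquad a\in H.
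\end{equation}

\begin{lem}\label{lem:x}
There is a linear operator $x$ on $M$ such that $xay=f_a(x)$ for all $a\in H$.
\end{lem}

\begin{proof}
We define $x$ on $M_m$ by induction on $m$, starting from $M_{-1}=0$, in such a
way that $xM_m\subset M_m$. Suppose that this has been done up to $m-1$, and
let $(a,\omega)$ be a basis vector of length $m$. If $f_a=0$, put
$x(a,\omega)=0$. Otherwise \eqref{eq:deg} gives
$$
\|\omega\|+\deg f_a\le m-1.
$$
Apply a monomial of $f_a$ to $\omega$ one letter at a time. After $i$ letters
the result lies in $M_{\|\omega\|+i}\subset M_{m-1}$, where $x$ is already
defined. Thus $f_a(x)\omega$ is a well defined element of $M_{m-1}$, and we put
$x(a,\omega)=f_a(x)\omega$. Since $ay\omega=(a,\omega)$, the lemma follows.
\end{proof}

Fix this $x$, and let $R$ be the unital algebra of operators generated by
$S\cup\{x,y,z\}$. For a finite sequence $w=(h_1,\ldots,h_k)$ in $H$ put
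$$
c_w=h_1y\,h_2y\cdots h_ky,\qquad c_w^*=zh_k^{-1}\cdots zh_2^{-1}\,zh_1^{-1},
$$
with $c_\emptyset=1$. The operator $c_w$ places $w$ in front of a sequence. The
operator $c_w^*$ removes the prefix $w$, and it annihilates the sequences that
do not begin with $w$.

\begin{lem}\label{lem:prefix}
For every $r\in R$ there is $N$ such that $ry^N$ is a finite sum of operators
$c_w$.
\end{lem}

\begin{proof}
Let $C_m$ be the span of the $c_w$ with $\|w\|\le m$. Since $c_wy=c_{(w,e)}$,
we have $C_my\subset C_m$. Therefore the sets
$$
C_m'=\{r\in R:\ ry^N\in C_m\mbox{ for some }N\}
$$
form an increasing sequence of subspaces, with $1\in C_0'$. It suffices to show
that $tC_m'\subset C_{m+1}'$ for all $t\in S\cup\{x,y,z\}$ and all $m\ge0$. We
use induction on $m$.

If $r\in C'_m$, then for large $N$ the operator $ry^N$ is a sum of terms $c_w$
with $w$ non-empty and $\|w\|\le m$. So we need only check that
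$tc_w\in C'_{m+1}$ for such a $w=(a,w')$. For $s\in S$ we have
$$
sc_w=c_{(sa,w')},\qquad yc_w=c_{(e,w)},\qquad zc_w\in\{c_{w'},0\},
$$
and these lie in $C_{m+1}$. Finally $xc_w=xay\,c_{w'}=f_a(x)c_{w'}$. If
$f_a\neq0$, then $\|w'\|+\deg f_a\le m-1$. The induction hypothesis, applied
one letter at a time, then gives $f_a(x)c_{w'}\in C'_{m-1}$.
\end{proof}

\begin{thm}\label{thm:ring}
The finitely generated $\bF_2$-algebra $R$ contains $H$ in its group of units
and has the following properties.
\begin{enumerate}
\item For each $r\in R$ there are infinitely many $n$ such that $xay=r$ for all
$a\in A_n$.
\item For each $r\in R\setminus\{0\}$ there are $u,v\in R$ with $urv=1$.
\end{enumerate}
\end{thm}

\begin{proof}
For 1, write $r=f(x)$ with $f\in\cP$, and take the indices $n(f,k)$, $k\in\bN$.

For 2, choose $\omega\in\Omega$ with $r\omega\ne0$, and write
$\omega=c_w\omega_0$, where $\omega_0=(e,e,\ldots)$. As $y\omega_0=\omega_0$,
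we have $rc_wy^N\ne0$ for all $N$. By Lemma \ref{lem:prefix}, for some $N$,
$$
rc_wy^N=c_{w_1}+\cdots+c_{w_k}
$$
with $k\ge1$ and distinct finite sequences $w_i$. Since $H$ is infinite, some
$b\in H$ occurs in none of the $w_i$. Then none of the sequences $(w_i,b)$ is a
prefix of another. Hence $c^*_{(w_1,b)}c_{(w_i,b)}$ equals $1$ for $i=1$ and
$0$ for $i>1$. Take $u=c^*_{(w_1,b)}$ and $v=c_wy^Nby$.
\end{proof}

\begin{rem}
The last step is modelled on the usual proof of simplicity for Leavitt algebras
and Cuntz algebras, cf.\ \cite{Cu}.
\end{rem}

\section{Bounded generation of $E_3(R)$}

Let $R$ be the ring of Theorem \ref{thm:ring}. For $i\ne j$ and $r\in R$, the
{\em elementary matrix} $e_{ij}(r)$ has ones on the diagonal, $r$ in position
$(i,j)$, and zeros elsewhere. The elementary $3\times3$ matrices generate a
subgroup $E_3(R)$ of $GL_3(R)$. With $[g,h]=ghg^{-1}h^{-1}$ and $i,j,k$
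distinct,
\begin{equation}\label{eq:steinberg}
e_{ij}(r)e_{ij}(s)=e_{ij}(r+s),\qquad [e_{ij}(r),e_{jk}(s)]=e_{ik}(rs).
\end{equation}
In characteristic $2$, the product $e_{ij}(1)e_{ji}(1)e_{ij}(1)$ is the matrix
of a transposition. So $E_3(R)$ contains the permutation matrices.

For a unit $d$ of $R$ put $D(d)=\diag(d,1,1)$. Let $\nu(d)$ be the least number
of elementary matrices with product $D(d)$, and let $\nu(d)=\infty$ if
$D(d)\notin E_3(R)$. Clearly $\nu(dd')\le\nu(d)+\nu(d')$. The next lemma
records classical identities of Whitehead and Vaserstein.

\begin{lem}\label{lem:units}
\begin{enumerate}
\item If $d,d'$ are units, then $\nu([d,d'])\le24$.
\item If $a,b\in R$ and $1+ba$ is a unit, then so is $1+ab$, and
$\nu(1+ab)\le\nu(1+ba)+4$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $W(d)=e_{12}(d)e_{21}(-d^{-1})e_{12}(d)$. Then
$\diag(d,d^{-1},1)=W(d)W(-1)$ is a product of six elementary matrices, and
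$$
D([d,d'])=\big[\diag(d,d^{-1},1),\ \diag(d',1,d'^{-1})\big].
$$
This proves 1. For 2, use
$$
\diag(1+ab,1,1)=e_{12}(a)\,e_{21}(b)\,\diag(1,1+ba,1)\,e_{12}(-a)\,e_{21}(-b),
$$
and note that conjugation by a permutation matrix preserves the set of
elementary matrices.
\end{proof}

\begin{lem}\label{lem:52}
Every element of $E_3(R)$ is a product of at most $52$ elementary matrices.
\end{lem}

\begin{proof}
We first reduce to a diagonal matrix. Let $g\in GL_m(R)$, where $m\in\{2,3\}$.
After at most one exchange of columns, we may assume $g_{11}\ne0$. Choose $u,v$
with $ug_{11}v=1$. In the following operations, $g_{ij}$ always denotes the
current entry.

Add the first column, multiplied on the right by $v(1-ug_{1m})$, to the last
column. Now $ug_{1m}=1$. Add the first row, multiplied on the left by
$(1-g_{mm})u$, to the last row. Now $g_{mm}=1$. Another $2(m-1)$ operations
clear the rest of the last row and column. Altogether, at most $2m+3$
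elementary operations bring $g$ to the form $\diag(g',1)$ with
$g'\in GL_{m-1}(R)$.

Doing this for $m=3$ and then for $m=2$, we transform any element of $E_3(R)$
into some $D(d)\in E_3(R)$ by at most $16$ operations. It remains to show that
$\nu(d)\le36$.

Choose distinct $h_1,h_2,\ldots\in H$, and put $j_i=h_iy$ and
$q_i=zh_i^{-1}$. By \eqref{eq:orth}, $q_ij_i=1$ and $q_ij_l=0$ for $i\ne l$.
Hence, for each $k$,
$$
\kappa_k(g)=1+\sum_{i,l=1}^k j_i\,(g-1)_{il}\,q_l
$$
defines a homomorphism from $GL_k(R)$ to the units of $R$. For any unit $c$ we
have $\kappa_k(\diag(c,1,\ldots,1))=\kappa_1(c)$. Also, Lemma \ref{lem:units}
with $a=q_1$ and $b=j_1(c-1)$ gives
\begin{equation}\label{eq:kappa}
\nu(c)\le\nu(\kappa_1(c))+4.
\end{equation}

Write $D(d)$ as a product of $k\ge2$ elementary matrices, and apply $\kappa_3$.
Since $\kappa_3(e_{il}(r))=1+(j_ir)q_l$ and $q_l(j_ir)=0$, we obtain
$$
d':=\kappa_1(d)=t_1t_2\cdots t_k,\qquad t_i=1+a_ib_i,\quad b_ia_i=0.
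$$
In $GL_k(R)$ let $U=\diag(t_1,\ldots,t_k)$ and
$\Delta=\diag(\delta_1,\ldots,\delta_k)$, where $\delta_1=1$ and
$\delta_i=(t_i\cdots t_k)^{-1}$ for $i\ge2$. Let $P$ be the cyclic permutation
matrix for which $P\Delta P^{-1}=\diag(\delta_2,\ldots,\delta_k,\delta_1)$.
With $\delta_{k+1}=1$ we get
$$
[\Delta,UP]\,U=\Delta U\,(P\Delta^{-1}P^{-1})
=\diag\big(\delta_it_i\delta_{i+1}^{-1}\big)_{i=1}^k=\diag(d',1,\ldots,1).
$$
Applying $\kappa_k$, we see that $\kappa_1(d')$ is a commutator of units times
$\kappa_k(U)$. Moreover
$$
\kappa_k(U)=1+\alpha\beta,\qquad
\alpha=\sum_i j_ia_iq_i,\qquad \beta=\sum_i j_ib_iq_i,
$$
and $\beta\alpha=\sum_i j_ib_ia_iq_i=0$. By Lemma \ref{lem:units},
$\nu(\kappa_1(d'))\le24+4$. Two applications of \eqref{eq:kappa} now give
$\nu(d)\le\nu(d')+4\le36$.
\end{proof}

We can now prove the group theoretic result on which the paper rests.

\begin{thm}\label{thm:embed}
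Let $H$ be a countable group, and let $A_1,A_2,\ldots$ be pairwise disjoint
non-empty finite subsets of $H$. Then $H$ is a subgroup of a simple group
$\Gamma$ with a finite generating set $T$, such that every length function
$\ell$ on $\Gamma$ satisfies
\begin{equation}\label{eq:bound}
\sup_{g\in\Gamma}\ell(g)\le
1000\Big(\max_{t\in T}\ell(t)+\limsup_{n\to\infty}\ \min_{a\in A_n}\ell(a)\Big).
\end{equation}
\end{thm}

\begin{proof}
By Theorem \ref{thm:hall} we may enlarge $H$ and assume that it is finitely
generated and simple. Being infinite, it is then perfect. Let $S$ and $R$ be as
in Section 4. By Lemma \ref{lem:units}, the injective homomorphism
$a\mapsto D(a)$ maps $H$ into $E_3(R)$.

Let $T$ consist of the permutation matrices and the matrices $e_{ij}(t)$ with
$t\in S\cup\{1,x,y,z\}$. By \eqref{eq:steinberg}, $T$ generates $E_3(R)$.

We first prove \eqref{eq:bound} for a length function $\ell$ on $E_3(R)$. We
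may assume that the upper limit is finite. Let $\lambda$ be any larger number,
and put $\sigma=\max_T\ell$. Given $r\in R$, Theorem \ref{thm:ring} provides
$a\in H$ with
$$
xay=r\qquad\mbox{and}\qquad\ell(D(a))\le\lambda.
$$
We have $e_{12}(a)=D(a)e_{12}(1)D(a)^{-1}$. Conjugating by permutation
matrices, and then using the commutator relation in \eqref{eq:steinberg} twice,
we find for all $i\ne j$
$$
\ell(e_{ij}(a))\le2\lambda+3\sigma,\qquad
\ell(e_{ij}(xa))\le4\lambda+8\sigma,\qquad
\ell(e_{ij}(xay))\le8\lambda+18\sigma.
$$
Thus every elementary matrix has length at most $8\lambda+18\sigma$. By Lemma
\ref{lem:52},
$$
\sup\ell\le52(8\lambda+18\sigma)\le1000(\sigma+\lambda),
$$
which gives \eqref{eq:bound} for $E_3(R)$.

Since $E_3(R)$ is non-trivial and finitely generated, it has a maximal proper
normal subgroup $N$. The group $\Gamma=E_3(R)/N$ is simple. It inherits
\eqref{eq:bound}, because length functions pull back to $E_3(R)$.

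It remains to check that $H$ embeds in $\Gamma$. The set
$I=\{r\in R:e_{ij}(r)\in N\}$ does not depend on $(i,j)$, and by
\eqref{eq:steinberg} it is a two-sided ideal. It is proper because $N$ is, so
$I=0$ by Theorem \ref{thm:ring}. If $D(a)\in N$, then
$e_{12}(a-1)=[D(a),e_{12}(1)]\in N$, and therefore $a=e$.
\end{proof}

\begin{rem}
The elimination in Lemma \ref{lem:52} is familiar for purely infinite simple
rings, see \cite{MM,AGP}. Spreading a long product along the diagonal is a
trick found in the work of Dennis and Vaserstein \cite{DV}. The strategy of
first bounding the elementary subgroups and then using bounded generation is
due to Shalom \cite{Sh}. Infinite simple groups that are boundedly generated by
cyclic subgroups were constructed by Muranov \cite{Mu}, using small
cancellation.
\end{rem}

\section{Uniformly Lipschitz actions on Banach spaces}

We now apply Theorem \ref{thm:embed} to the annuli of Lemma \ref{lem:annuli}.

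\begin{thm}\label{thm:transfer}
Let $\cY_1,\cY_2,\ldots$ be stable classes, and let $G,G_1,G_2,\ldots$ be
countable groups.
\begin{enumerate}
\item Assume that, for each $i$, the group $G_i$ has no coarse embedding into a
member of $\cY_i$. Then there are constants $K_i$ and an infinite simple group
$\Gamma\supset G$, with a finite generating set $T$, such that every coarsely
invariant map $F:\Gamma\to Y\in\cY_i$ with control $\rho$ satisfies
\begin{equation}\label{eq:diam}
\diam F(\Gamma)\le1000\big(\sigma+\rho(K_i\sigma)\big),
\qquad\mbox{where }\sigma=\max_{t\in T}\ell_F(t).
\end{equation}
\item Assume only that, for each $i$, the group $G_i$ has no proper isometric
action on a member of $\cY_i$. Then the same conclusion holds with $F$restricted to orbit maps of isometric actions of $\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:hall}, some finitely generated group $H$ contains the
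direct sum of $\bZ$, $G$ and all the $G_i$. In case 1 let $\cF_i$ be the family
of all maps from $H$ to members of $\cY_i$. In case 2 let it be the family of
orbit maps of isometric actions of $H$ on members of $\cY_i$. A coarse
embedding of $H$ restricts to one of $G_i$, so $\cF_i$ contains no coarse
embedding. Let $K_i$ and $m'=m_i'(m)$ be given by Lemma \ref{lem:annuli}. Put
$$
m_1=1,\qquad m_{n+1}=\max_{i\le n}m_i'(m_n),\qquad
A_n=\{a\in H:\ m_n<|a|\le m_{n+1}\}.
$$
The sets $A_n$ are finite and pairwise disjoint, and they are non-empty because
$H$ is infinite. Take $\Gamma$ and $T$ from Theorem \ref{thm:embed}, and add the
generators of $H$ to $T$.

Let $F:\Gamma\to Y\in\cY_i$ be as in the statement. If $\sigma=0$, then
$\ell_F=0$ and $F$ is constant, so assume $\sigma>0$. By \eqref{eq:lF},
$$
d(F(g),F(h))\le\sigma\,|g^{-1}h|,\qquad g,h\in H.
$$
After the metric of $Y$ is divided by $\sigma$, the restriction $F|_H$ is
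therefore a $1$-Lipschitz member of $\cF_i$. For each $n\ge i$, Lemma
\ref{lem:annuli} yields $g,h\in H$ with $g^{-1}h\in A_n$ and, in the original
metric, $d(F(g),F(h))\le K_i\sigma$. The second inequality in \eqref{eq:lF}
gives
$$
\min_{a\in A_n}\ell_F(a)\le\rho(K_i\sigma),\qquad n\ge i.
$$
Since $\diam F(\Gamma)\le\sup\ell_F$, \eqref{eq:diam} follows from
\eqref{eq:bound}.
\end{proof}

\begin{thm}\label{thm:main}
Every countable group is a subgroup of an infinite simple group $\Gamma$, with
a finite generating set $T$, which has the following properties.
\begin{enumerate}
\item Let $Y$ be a metric space that embeds coarsely into a Banach lattice of
finite cotype or into the predual of a von Neumann algebra. Then every coarsely
invariant map $\Gamma\to Y$ is bounded. In particular, every uniformly
Lipschitz action of $\Gamma$ on $Y$ has bounded orbits.
\item There is a constant $C$ such that, if $L\ge1$ and $\Gamma$ acts by
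$L$-Lipschitz maps on a subset $Y$ of an $L^1$-space, then
$$
\sup_{g\in\Gamma}\|g\xi-\xi\|\le CL^2\max_{t\in T}\|t\xi-\xi\|,
\qquad\xi\in Y.
$$
\end{enumerate}
In particular, $\Gamma$ has the properties $(\bar F_{L^1})$ and
$(\bar F_{\ell^1})$.
\end{thm}

\begin{proof}
Apply part 1 of Theorem \ref{thm:transfer} to the countably many classes of
Example \ref{ex:stable}, with every $G_i$ equal to the group of Theorem
\ref{thm:monster}. Then 1 follows from Lemma \ref{lem:length} and Example
\ref{ex:orbit}.

For 2, let $\cY_i$ be one of these classes containing all $L^1$-spaces, and let
$F(g)=g\xi$. We may take $\rho(t)=Lt$, and
$\sigma\le L\max_{t\in T}\|t\xi-\xi\|$. So \eqref{eq:diam} gives the estimate
with $C=1000(1+K_i)$.
\end{proof}

\begin{rem}
Containing the group of Theorem \ref{thm:monster} rules out proper actions on
$L^1$, but not unbounded ones. Osajda's groups themselves fail
$(\bar F_{\ell^1})$ \cite[Section 2.2]{DM}. Fixed point theorems for random
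groups built from expanders were proved by Gromov \cite{Gr} and by Naor and
Silberman \cite{NS}. They concern isometric actions on uniformly convex spaces,
and so they do not apply to renormings of $L^1$.
\end{rem}

\begin{cor}
Let $\Gamma$ be as in Theorem \ref{thm:main}. Every quasi-cocycle for a
uniformly bounded representation of $\Gamma$ on a closed subspace of an
$L^p$-space, $1\le p<\infty$, is bounded. Every uniformly Lipschitz action of
$\Gamma$ on a metric space of finite asymptotic dimension has bounded orbits.
\end{cor}

\begin{proof}
The first assertion follows from Example \ref{ex:orbit}, since $L^p$ is a
Banach lattice of finite cotype. The second holds because metric spaces of
finite asymptotic dimension embed coarsely into Hilbert space
\cite[Chapter 11]{Roe}.
\end{proof}

Thus $\Gamma$ acts properly on the $\ell^2$-sum of the spaces
$\ell^{2n}(\Gamma)$ by \cite{HP}, whereas all its uniformly Lipschitz actions on
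finite partial sums have bounded orbits. Our last result shows that, for a
stable class, the only alternative to a properness theorem for all groups is a
group whose orbits are always bounded.

\begin{cor}\label{cor:alt}
For a stable class $\cY$, exactly one of the following holds.
\begin{enumerate}
\item Every countable group has a proper isometric action on a member of $\cY$.
\item Every countable group lies in an infinite, finitely generated simple
group whose isometric actions on members of $\cY$ all have bounded orbits.
\end{enumerate}
\end{cor}

\begin{proof}
If 1 fails, then 2 holds by part 2 of Theorem \ref{thm:transfer}, with
$\cY_i=\cY$ for all $i$. The two cases exclude each other, because a proper
action of an infinite group has unbounded orbits.
\end{proof}

\begin{ex}
The complete CAT(0) spaces form a stable class with $p=2$, and an isometric
action on such a space with bounded orbits has a fixed point
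\cite[Chapters II.1--II.3]{BH}. Hence an infinite finitely generated group with
the fixed point property for all complete CAT(0) spaces exists if and only if
some countable group has no proper isometric action on a complete CAT(0) space.
We do not decide whether this is the case.
\end{ex}

\end{document}
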